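# Deterministic Approximate Counting for Nondeterministic Branching Programs and Multidimensional Knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic algorithm that approximates, within a factor $1\pm\varepsilon$, the number of words of length $n$ accepted by a nondeterministic automaton with $k$ states. Up to polynomial factors, it runs in time $\exp(O(k^{1/3}\log^2(nk/\varepsilon)))$. We know of no earlier deterministic scheme whose running time is subexponential in $k$. Such a bound also holds for tree automata, and for two-terminal reliability in acyclic networks with $k$ vertices.

The same method nearly settles the dependence on the number of constraints in multidimensional knapsack. With $k$ constraints we count deterministically in time $n^{O(k)}\,\mathsf{poly}(\log W,1/\varepsilon)$, where the previous deterministic bound was $(n/\varepsilon)^{O(k^2)}\log W$. Under the Exponential Time Hypothesis, our exponent is optimal up to a power of $\log k$. For additive error, we handle any function of $k$ halfspaces in time $2^{O(k)}\,\mathsf{poly}(n,\log W,1/\varepsilon)$.

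All the algorithms rest on one theorem about branching programs whose states are only partially ordered.

# 1 Introduction

Gopalan, Klivans and Meka [GKM10] and Štefankovič, Vempala and Vigoda [SVV10] showed that knapsack solutions can be counted approximately without randomness. The algorithm of [GKM10] applies to any branching program whose states are totally ordered by their sets of accepting suffixes. Many counting problems have a natural branching program with no such order. In this paper we give deterministic algorithms for programs whose states are vectors in $k$ dimensions, compared coordinate by coordinate.

Our first example is #NFA: given a nondeterministic automaton with $k$ states and a length $n$ in unary, count the accepted words of that length. The problem is #P-hard. Arenas, Croquevielle, Jayaram and Riveros gave polynomial-time randomized approximation schemes for it and for its analogue on trees [ACJR21a, ACJR21b]. The deterministic methods known to us enumerate either all words or all $2^k$ sets of states.

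An *$\varepsilon$-approximation* of $Z$ is a number in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$. Throughout, $n\ge2$, $0<\varepsilon\le1/2$, and $\mathcal L$ is the bit length of the input.

**Theorem 1.1** (nondeterministic automata). *Given a nondeterministic automaton with $k$ states, an $\varepsilon$-approximation to the number of accepted words of length $n$ can be computed deterministically in time*
$$\exp\big(O(k^{1/3}\log^2(nk/\varepsilon))\big)\cdot\mathsf{poly}(\mathcal L).$$
*The same holds for nondeterministic read-once branching programs of width $k$ with a fixed variable order, and for the number of $n$-node binary trees accepted by a tree automaton with $k$ states.*

The algorithm also allows integer weights on the transitions, written in binary. This gives a bound for random networks that is subexponential in the number of vertices.

**Theorem 1.2** (reliability and longest paths). *Let $G$ be a simple directed acyclic graph on $k$ vertices, with terminals $s,s'$. Each edge independently takes one of two lengths in $\mathbb Z\cup\{-\infty\}$, with given rational probabilities. An $\varepsilon$-approximation to the probability that some $s$–$s'$ path is longer than a given threshold can be computed deterministically in time $\exp(O(k^{1/3}\log^2(k/\varepsilon)))\cdot\mathsf{poly}(\mathcal L)$.*

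With lengths $0$ and $-\infty$ this is two-terminal reliability, for which Feng and Guo [FG24] gave a randomized scheme.

We next turn to multidimensional knapsack. Here we are given $a_1,\dots,a_k\in\mathbb Z_+^n$ and $b_1,\dots,b_k\in\mathbb Z_+$, and must count the $x\in\{0,1\}^n$ with $a_j\cdot x\le b_j$ for all $j$. Morris and Sinclair [MS04] gave a randomized scheme for fixed $k$, and Dyer [Dye03] gave one running in time $n^{O(k)}/\varepsilon^2$. The deterministic bound in [GKM10] is $(n/\varepsilon)^{O(k^2)}\log W$, where $W$ is the total weight. We obtain an exponent of $n$ that is linear in $k$, and an exponent of $1/\varepsilon$ that does not depend on $k$.

**Theorem 1.3** (multidimensional knapsack). *An $\varepsilon$-approximation to the number of solutions of $k$ knapsack constraints can be computed deterministically in time $n^{O(k)}\cdot\mathsf{poly}(\mathcal L,1/\varepsilon)$.*

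The exponent is close to optimal, even for very crude approximations.

**Theorem 1.4** (lower bound). *Assume the Exponential Time Hypothesis (ETH). There are constants $c,C>0$ such that, for every computable $f$, no algorithm approximates the number of solutions of $k$ knapsack constraints within a factor $n^{ck}$ in time $f(k)\,n^{k/\log^Ck}$. This holds even if all weights are at most $n$.*

Under randomized ETH the same proof rules out randomized algorithms. For additive error, however, $k$ can be removed from the exponent of $n$. In the next theorem the weights may have either sign.

**Theorem 1.5** (functions of halfspaces). *Given halfspaces $h_1,\dots,h_k$ on $\{0,1\}^n$ and the truth table of $g:\{0,1\}^k\to\{0,1\}$, the probability that $g(h_1(x),\dots,h_k(x))=1$ can be computed to within $\pm\varepsilon$ deterministically in time $2^{O(k)}\,\mathsf{poly}(\mathcal L,1/\varepsilon)$. Here $x$ may be uniform, or drawn from any explicitly given small-space source.*

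Since the truth table has $2^k$ entries, this is polynomial in the input length and $1/\varepsilon$.

We do not obtain polynomial time in Theorems 1.1 and 1.2, so the full derandomization of these problems remains open. A factor $\log^{O(1)}k$ also remains between the exponents in Theorems 1.3 and 1.4.

## 1.1 Outline of our Algorithms

**States as vectors.** In each problem above, a prefix of the input is summarized by a vector with $k$ coordinates. For knapsack it lists the partial sums, and for an automaton it marks the reachable states. Once the suffix is fixed, the outcome depends only on whether this vector lies in an orthant $\{y:y\le t\}$. So we read the input one symbol at a time and maintain a small weighted set of vectors that treats every orthant almost correctly.

**Reweighting in place of rounding.** With a total order, one can round each state to a nearby representative. In $k$ dimensions this produces a grid with $(n/\varepsilon)^{\Omega(k)}$ points. We never move a state. Instead, we find a short list of sets whose measures determine the measure of every orthant up to a small error. Linear programming then gives new weights, supported on few states, that preserve these measures exactly.

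We construct the list in two ways. The first splits repeatedly at medians and yields $2^{O(k)}\mathsf{poly}(1/\delta)$ sets for error $\delta$. The second uses a short description of the orthant to discard almost all states that could violate more than $k^{2/3}$ of its inequalities. On the remaining states, the orthant is approximated by a polynomial of degree about $k^{1/3}$.

## 1.2 Related Work

For a single knapsack constraint, recent work has concentrated on the running time [FJ25, JPS26, CMMZ26]. For functions of $k$ halfspaces, the method of [GKM10] gives additive error in time $(n/\varepsilon)^{O(k)}$. Pseudorandom generators are known for functions of halfspaces [GOWZ10], for intersections [OST19] and for thresholds [QYZZ26]. Their seed lengths do not give polynomial time when $k$ is unbounded and $\varepsilon=1/n$.

Our proofs draw on several known ideas:

- Repeatedly merging and shrinking weighted sets is the standard way to construct geometric approximations deterministically [CM96].
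- The tree in Lemma 3.2 is a truncated, weighted range tree [Ben80].
- Lemma 3.3 combines a fingerprint argument in the style of Kleitman and Winston [KW82] with the Chebyshev polynomials of Linial and Nisan [LN90]. The polynomials alone would give $k^{1/2}$ in place of $k^{1/3}$. Similar trade-offs give cube roots in DNF learning [KS04] and in quantum protocols for disjointness under product distributions [BGK15].
- The grouping in Lemma 3.4 is related to sensitivity sampling [LS10].
- Theorem 1.3 uses Dyer's rounding in the same way as [GKM10].
- Doron-Arad, Kulik and Manurangsi [DKM24] reduce constraint satisfaction to the optimization version of multidimensional knapsack. Our lower bound encodes constraints in a similar spirit, and duplicates items to obtain a gap in the count.

# 2 Preliminaries

## 2.1 Max-Plus Branching Programs

Let $\overline{\mathbb Z}=\mathbb Z\cup\{-\infty\}$. For $M\in\overline{\mathbb Z}^{k\times k}$ and $y\in\overline{\mathbb Z}^k$, put $(M\otimes y)_j=\max_l(M_{jl}+y_l)$.

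**Definition 2.1** (max-plus program). *A max-plus program of width $k$ and length $n$ over an alphabet $\Sigma$ consists of a start vector $y_0\in\overline{\mathbb Z}^k$ and matrices $M_i^a\in\overline{\mathbb Z}^{k\times k}$ for $i\in[n]$, $a\in\Sigma$. Its output on $x\in\Sigma^n$ is*
$$y(x)=M_n^{x_n}\otimes\cdots\otimes M_1^{x_1}\otimes y_0 .$$

Equivalently, the program is a layered graph with labeled, weighted edges, where $-\infty$ denotes a missing edge. Then $y(x)_j$ is the weight of the heaviest path labeled $x$ that ends at vertex $j$.

For $t\in(\mathbb Z\cup\{\pm\infty\})^k$, the *orthant* $O(t)$ is $\{y\in\overline{\mathbb Z}^k:y_j\le t_j\text{ for all }j\}$. We write $O^c(t)$ for its complement. All measures in this paper are nonnegative and finitely supported. We write $\nu\approx_\eta\mu$ if
$$e^{-\eta}\mu(O^c(t))\le\nu(O^c(t))\le e^{\eta}\mu(O^c(t))\qquad\text{for every }t .$$

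**Claim 2.2.** *The relation $\approx_\eta$ is preserved under nonnegative linear combinations, and under taking images by a map $y\mapsto M\otimes y$. If $\nu\approx_\eta\mu$ and $\nu'\approx_{\eta'}\nu$, then $\nu'\approx_{\eta+\eta'}\mu$.*

*Proof.* Only the statement about images needs an argument. We have $M\otimes y\le t$ if and only if $y_l\le t'_l$ for all $l$, where
$$t'_l=\min\{t_j-M_{jl}:M_{jl}\ne-\infty\}$$
and an empty minimum is $+\infty$. So the preimage of $O^c(t)$ is $O^c(t')$. □

## 2.2 Small-Space Sources

**Definition 2.3** (small-space source [KRVZ06]). *A source is a graph with layers $0,\dots,n$ and one vertex in layer $0$. Each edge joins consecutive layers and carries a label in $\Sigma$ and a rational probability. The probabilities leaving each vertex before the last layer sum to one. A sample is the sequence of labels along a random path.*

The graph is part of the input. Product distributions need one vertex per layer. The uniform distribution on the accepting inputs of a deterministic read-once branching program is a source on the same graph, whose probabilities are found by counting accepting suffixes.

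# 3 Sparsifying a Measure on Vectors

**Definition 3.1** (test family). *Let $\mu$ be a probability measure with support $X\subseteq\overline{\mathbb Z}^k$. A family $\mathcal F$ of subsets of $X$, with $X\in\mathcal F$, is a $\delta$-test family if the following holds. Every measure $\nu$ on $X$ that agrees with $\mu$ on all members of $\mathcal F$ satisfies $|\nu(O)-\mu(O)|\le\delta$ for every orthant $O$.*

We give two constructions, for $0<\delta\le1/2$. Each takes time polynomial in its size bound and in the description of $\mu$.

## 3.1 A Test Family from Medians

**Lemma 3.2.** *One can construct a $\delta$-test family of size $2^{O(k)}\delta^{-O(1)}$.*

*Proof.* Choose $L=O(k+\log(1/\delta))$ with $4^k(2/3)^L\le\delta$. We build a tree whose nodes are triples $(Y,j,h)$ with $Y\subseteq X$ and $\mu(Y)\le2^{-h}$. The root is $(X,1,0)$.

A node with $j=k+1$ is a *full leaf*. Any other node with $h=L$ is a *small leaf*. At each remaining node, let $c$ be a weighted median of coordinate $j$ on $Y$, chosen arbitrarily if $Y$ is empty. Let $Y_<$, $Y_\le$ and $Y_>$ be the parts of $Y$ where $y_j<c$, $y_j\le c$ and $y_j>c$. The first and third have measure at most $\mu(Y)/2$. The children are
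$$(Y_<,\,j,\,h+1),\qquad(Y_\le,\,j+1,\,h),\qquad(Y_>,\,j,\,h+1).$$
Let $\mathcal F$ consist of $X$ and the sets at the leaves. There are at most $3^{k+L}$ leaves.

Fix $O=O(t)$ and explore the tree from the root. At a node with median $c$, visit the first child if $t_j<c$, and visit the other two children otherwise. In either case the visited children are disjoint and cover $O\cap Y$. By induction, all points at a visited node $(Y,j,h)$ satisfy the first $j-1$ inequalities of $O$. So the visited leaves are disjoint and cover $O\cap X$, and the full ones lie inside $O$.

At each node we visit at most one child that raises $j$ and one that raises $h$. Hence the number of visited leaves is at most
$$\binom{k+L}{k}\le4^k(4/3)^L .$$
The visited small leaves therefore have total measure at most $4^k(4/3)^L2^{-L}\le\delta$. If $\nu$ agrees with $\mu$ on $\mathcal F$, then $\nu(O)$ and $\mu(O)$ both lie in $[\alpha,\alpha+\delta]$, where $\alpha$ is the measure of the visited full leaves. □

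## 3.2 A Test Family of Subexponential Size

**Lemma 3.3.** *One can construct a $\delta$-test family of size $\exp(O(k^{1/3}\log^2(k/\delta)))$.*

*Proof.* Put $\delta_0=\delta/4$ and $\ell=\max(2,\lceil k^{2/3}\rceil)$.

**Reducing to a grid.** A *$j$-segment* is either the empty set or a set $\{y\in X:y_j\le c\}$. The $j$-segments form a chain. For every multiple $\alpha\in[0,1]$ of $\delta_0/k$, keep the smallest $j$-segment of measure at least $\alpha$ and the largest of measure at most $\alpha$. Also keep $X$. This leaves at most $q=O(k/\delta)$ *grid segments* for each $j$, one of which is empty.

Every $j$-segment lies between two grid segments whose measures differ by at most $\delta_0/k$. A *grid orthant* is an intersection $I_1\cap\dots\cap I_k$, where $I_j$ is a grid $j$-segment. Within $X$, every orthant thus lies between two grid orthants whose measures differ by at most $\delta_0$. It suffices to achieve error $3\delta_0$ on grid orthants.

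**A short description of a grid orthant.** Consider the following procedure, which asks questions about a grid orthant $O=I_1\cap\dots\cap I_k$. It maintains grid segments $J_j\subseteq I_j$, initially empty, and a set $Y\supseteq O$, initially $X$. At every moment, let $H$ be the set of points of $Y$ that lie outside more than $\ell$ of the segments $J_1,\dots,J_k$.

> While $\mu(H)>\delta_0$:
>
> 1. Take the first $j$ with $\mu(H\setminus J_j)\ge(\ell/k)\,\mu(H)$.
> 2. Ask whether $I_j\ne J_j$.
> 3. If yes, replace $J_j$ by the next larger grid segment. If no, replace $Y$ by $Y\cap J_j$.

A suitable $j$ exists because $\sum_j\mu(H\setminus J_j)\ge\ell\mu(H)$. For this $j$ we have $J_j\neq X$, so the next grid segment exists. Both answers preserve $J_j\subseteq I_j$ and $Y\supseteq O$.

The set $H$ never grows, and each "no" removes at least an $\ell/k$ fraction of its measure. So any sequence of answers contains at most $r=\lceil(k/\ell)\ln(1/\delta_0)\rceil$ answers "no". It also contains at most $kq$ answers "yes". A run is determined by the number of "yes" answers preceding each "no". Hence, over all grid orthants, there are at most $(kq+2)^r$ final pairs $(Y,H)$. We list them by exploring both answers to every question.

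**The family.** Let $T_d$ be the Chebyshev polynomial of degree $d$, and set
$$p(z)=T_d\Big(\frac{\ell+1-2z}{\ell-1}\Big)\Big/\,T_d\Big(\frac{\ell+1}{\ell-1}\Big).$$
Then $p(0)=1$. On $[1,\ell]$ the numerator has absolute value at most one, while the denominator is at least $\frac12(1+2/\sqrt\ell)^d$. So for some $d=O(\sqrt\ell\log(1/\delta))$ we have $|p|\le\delta_0$ on $[1,\ell]$.

Let $\mathcal F$ contain $X$. For each final pair $(Y,H)$, add $H$ and all intersections of $Y\setminus H$ with at most $d$ grid segments. Both $r$ and $d$ are $O(k^{1/3}\log(1/\delta))$, so
$$|\mathcal F|\le(kq+2)^{r+d+1}=\exp(O(k^{1/3}\log^2(k/\delta))).$$

**The error.** Let $\nu$ agree with $\mu$ on $\mathcal F$. Fix a grid orthant $O$ with final pair $(Y,H)$, and recall that $O\subseteq Y$. Since $\nu(H)=\mu(H)\le\delta_0$, the two measures of $O\cap H$ differ by at most $\delta_0$.

Let $N(y)$ be the number of $j$ with $y\notin I_j$. On $Y\setminus H$ we have $N\le\ell$, because $J_j\subseteq I_j$. So $p(N)$ is within $\delta_0$ of the indicator of $O$ at every point of $Y\setminus H$. Moreover, $p(N)$ is a linear combination of products of at most $d$ indicators of grid segments. Its integrals over $Y\setminus H$ under $\mu$ and $\nu$ are therefore equal. Both measures have total mass one, so the two measures of $O\setminus H$ differ by at most $2\delta_0$. □

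## 3.3 From Additive to Relative Error

Let $D(k,\delta)$ be the smaller of the size bounds in Lemmas 3.2 and 3.3.

**Lemma 3.4.** *Let $0<\eta\le1$, and put $\delta=\eta/16k$, $D=D(k,\delta)$ and $R=\lceil D/\delta\rceil$. Let $\mu$ be a measure on $\overline{\mathbb Z}^k$ with integer weights and total mass at most $2^B$. In time polynomial in $D$, $B$, $1/\eta$ and the description of $\mu$, one can find $\nu\approx_\eta\mu$ supported on at most $(B+1)D$ points of the support of $\mu$. The weights of $\nu$ are multiples of $1/R$, and its total mass is at most that of $\mu$.*

*Proof.* For $y$ in the support, let
$$m(y)=\min_j\ \mu\{y':y'_j\ge y_j\}.$$
For $0\le r\le B$, let $X_r$ be the set of points with $2^r\le m(y)<2^{r+1}$.

Fix $j$. The points with $\mu\{y':y'_j\ge y_j\}<2^{r+1}$ have total mass less than $2^{r+1}$, as one sees by considering the one with the least $j$th coordinate. Hence $\mu(X_r)\le k2^{r+1}$.

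For each nonempty $X_r$, construct a $\delta$-test family $\mathcal F$ for the normalized restriction of $\mu$ to $X_r$. The linear system
$$\nu_r\ge0\text{ on }X_r,\qquad\nu_r(F)=\mu(F)\quad(F\in\mathcal F)$$
is feasible. A basic solution has at most $D$ nonzero weights and can be found in polynomial time. Round its weights down to multiples of $1/R$. This loses mass at most $\delta\le\delta\mu(X_r)$. For every $t$ we then have
$$|\nu_r(O^c(t))-\mu(X_r\cap O^c(t))|\le2\delta\,\mu(X_r).$$

Let $\nu=\sum_r\nu_r$. Fix $t$ and put $u=\mu(O^c(t))$. If some $y\in X_r$ has $y_j>t_j$, then $u\ge m(y)\ge2^r$. So the classes with $2^r>u$ miss $O^c(t)$ and contribute no error. Therefore
$$|\nu(O^c(t))-u|\le2\delta\sum_{r:\,2^r\le u}k2^{r+1}\le8k\delta u=\eta u/2 .$$
For $\eta\le1$ this implies $\nu\approx_\eta\mu$. □

# 4 Counting with Max-Plus Programs

**Theorem 4.1** (Main). *Given a max-plus program of width $k$ and length $n$, and a small-space source, let $\mu$ be the law of $y(x)$ for $x$ drawn from the source. A measure $\nu\approx_\varepsilon\mu$ can be computed deterministically in time polynomial in the input length and in*
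$$\min\Big\{2^kn/\varepsilon,\ \exp\big(k^{1/3}\log^2(nk/\varepsilon)\big)\Big\}.$$

For every $t$, the number $\nu(O^c(t))$ is a $2\varepsilon$-approximation of $\mu(O^c(t))$. Consequently $1-\nu(O^c(t))$ is within $2\varepsilon$ of $\mu(O(t))$. We derive the applications first and prove the theorem in Section 4.3.

## 4.1 Automata and Networks

*Proof of Theorem 1.1 for words and branching programs.* Represent a set of states by the vector that is $0$ on the set and $-\infty$ elsewhere. Give each transition weight $0$ and each missing transition weight $-\infty$. Then $y(x)$ represents the states reachable on $x$.

Let $t_j=-1$ for accepting states and $t_j=+\infty$ for the others. The word $x$ is accepted exactly when $y(x)\in O^c(t)$. Apply Theorem 4.1 with the uniform source and multiply by $|\Sigma|^n$. □

*Proof of Theorem 1.2.* Use one coordinate for each vertex, and start with $0$ at $s$ and $-\infty$ elsewhere. Read the edges in the topological order of their tails. The input symbol for an edge $(u,v)$ selects its length $\lambda$, and the update is
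$$y_v\leftarrow\max(y_v,\,y_u+\lambda).$$
This is a max-plus program of width $k$ and length at most $k^2$. All edges into $u$ are read before any edge out of $u$, so the final $y_{s'}$ is the length of the longest $s$–$s'$ path. The event that it exceeds the threshold is the complement of an orthant. Apply Theorem 4.1 with the given product distribution. □

## 4.2 Halfspaces and Multidimensional Knapsack

*Proof of Theorem 1.5.* Let $h_j$ be the indicator of $a_j\cdot x\le b_j$, with integer coefficients. A program with diagonal matrices computes $y(x)=(a_1\cdot x,\dots,a_k\cdot x)$. Expand $g$ as a multilinear polynomial:
$$g(h_1,\dots,h_k)=\sum_{S\subseteq[k]}c_S\prod_{j\in S}h_j .$$
By Möbius inversion, $|c_S|\le2^{|S|}$, so $\sum_S|c_S|\le3^k$. Each product is the indicator that $y(x)$ lies in an orthant. One application of Theorem 4.1 with error $\varepsilon/(2\cdot3^k)$ estimates all of their expectations well enough. □

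*Proof of Theorem 1.3.* If $b_j=0$, delete constraint $j$ together with the items that have positive weight in it. Let $Z$ be the number of solutions.

We recall Dyer's rounding [Dye03]. Put $a'_{ji}=\lfloor n^2a_{ji}/b_j\rfloor$ and
$$U=\{x:a'_j\cdot x\le n^2\text{ for all }j\}.$$
Every solution lies in $U$, and every $x\in U$ satisfies $a_j\cdot x\le b_j+b_j/n$. If $x\in U$ violates constraint $j$, then it contains an item with $a_{ji}>b_j/n$, and removing that item repairs the constraint. So every element of $U$ becomes a solution after at most $k$ removals. This gives $|U|\le(n+1)^kZ$.

The set $U$ is accepted by a deterministic read-once branching program of width $n^{O(k)}$ that stores the rounded partial sums. We can therefore compute $|U|$, and a source for the uniform distribution on $U$, in time $n^{O(k)}$. Apply Theorem 1.5 to this source, with $g$ the conjunction of the original constraints and additive error $\varepsilon(n+1)^{-k}$. Multiplying the answer by $|U|$ gives $Z$ to within $\varepsilon Z$.

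The degree of the polynomial in Theorem 1.5 does not depend on $k$. So the total time is $n^{O(k)}\,\mathsf{poly}(\mathcal L,1/\varepsilon)$. □

## 4.3 Proof of Theorem 4.1

Set $\eta=\varepsilon/n$, and let $D$ and $R$ be as in Lemma 3.4. Both are polynomial in the minimum displayed in the theorem.

For a vertex $v$ in layer $i$ of the source, let $\mu_v(y)$ be the probability that the random path visits $v$ and the program is in state $y$ after $i$ symbols. At the start vertex this is the unit mass at $y_0$. Write $p_e$ and $a(e)$ for the probability and label of an edge $e$, and $M_*\mu$ for the image of $\mu$ under $y\mapsto M\otimes y$. Then
$$\mu_v=\sum_{e=(u,v)}p_e\,\big(M_i^{a(e)}\big)_*\,\mu_u .\tag{4.1}$$

The algorithm computes measures $\nu_v$ layer by layer, starting from the exact measure in layer $0$. To obtain $\nu_v$, it evaluates the right side of (4.1) with $\nu_u$ in place of $\mu_u$. It then scales the weights to integers, applies Lemma 3.4, and scales back.

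By Claim 2.2 and induction, $\nu_v\approx_{i\eta}\mu_v$ in layer $i$. The sum of the $\nu_v$ over the last layer is the required measure.

It remains to bound the running time. Let $Q$ be a common denominator of the $p_e$, with bit length at most the input length. Inductively, the weights of $\nu_v$ in layer $i$ are multiples of $(QR)^{-i}$, and the total mass in each layer is at most one. Lemma 3.4 is thus always applied with $B=O(n\log(QR))$, and each $\nu_v$ has at most $(B+1)D$ points.

Each point is an actual state of the program, so its coordinates have polynomial bit length. Before sparsification, the support is larger by a factor of at most the number of edges of the source. Every step therefore takes time polynomial in $D$, $R$ and the input length. □

## 4.4 Tree Automata

*Proof of Theorem 1.1 for trees.* We consider ordered trees with labels in $\Sigma$, in which every node has zero or two children. Represent each tree by the vector of states that the automaton can reach at its root. Let $\mu_s(y)$ be the number of $s$-node trees with vector $y$. The measure $\mu_1$ is known exactly.

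If the root has label $a$ and its subtrees have vectors $y'$ and $y''$, the tree has a vector $\phi_a(y',y'')$ determined by the transition rules. Hence
$$\mu_s=\sum_{a\in\Sigma}\ \sum_{s'+s''=s-1}(\phi_a)_*(\mu_{s'}\times\mu_{s''}).$$
Put $\nu_1=\mu_1$. For $s>1$, compute $\nu_s$ by evaluating this formula on the $\nu_{s'}$ and applying Lemma 3.4, after scaling, with $\eta=\varepsilon/2n$.

When either argument of $\phi_a$ is fixed, it is a map $y\mapsto M\otimes y$ in the other argument. By Claim 2.2 we may therefore replace the two factors of the product one at a time. Induction gives $\nu_s\approx_{s\eta}\mu_s$, since $s'\eta+s''\eta+\eta=s\eta$.

The weights of $\nu_s$ are multiples of $R^{-s}$, and its total mass is at most $(4|\Sigma|)^s$. So we may take $B=O(n\log(R|\Sigma|))$, and the running time is bounded as in Section 4.3. The accepted trees are those whose vectors lie in the set $O^c(t)$ of Section 4.1. □

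# 5 A Lower Bound for Multidimensional Knapsack

A 2-CSP has variables taking values in $[q]$, and constraints that each list the allowed values of two distinct variables. We use the following result.

**Theorem 5.1** (Bafna, Karthik C. S. and Minzer [BKM25]). *Assume ETH. There is a constant $C_0$ such that, for every computable $f$, no algorithm running in time $f(K)\,q^{K/\log^{C_0}K}$ solves the following problem. Given a 2-CSP with $K$ variables, $O(K)$ constraints and alphabet $[q]$, distinguish the case where it is satisfiable from the case where every assignment satisfies at most half of the constraints.*

We also use expanders, as in the degree reduction of [PY91]. There are constants $d,h>0$ such that every finite set carries a graph of maximum degree at most $d$ in which each set $A$ of at most half the vertices has at least $h|A|$ outgoing edges.

*Proof of Theorem 1.4.* Take an instance as in Theorem 5.1, with $M$ constraints. We may assume that no variable is unused, so $M=\Theta(K)$. By adding unused symbols we may assume $q\ge\max(M,2)$. Put
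$$\gamma=\frac1{2+4d/h},\qquad T=(2q)^{\lceil4/\gamma\rceil}.$$

For each constraint $e$ and each pair of values that it allows, create $T$ identical items, which we call $e$-items. We impose two kinds of knapsack constraints. All weights not mentioned are zero.

1. For each $e$, give every $e$-item weight $1$, with capacity $1$.
2. For each variable $v$, place an expander on the CSP constraints containing $v$. Exhaustive search finds one in time depending only on $K$. For each ordered pair $(e,e')$ of neighbors, add a knapsack constraint with capacity $q+1$. An $e$-item that assigns $\alpha$ to $v$ has weight $\alpha$, and an $e'$-item that assigns $\alpha'$ to $v$ has weight $q+1-\alpha'$.

The first kind allows at most one $e$-item for each $e$. The knapsack constraints for $(e,e')$ and $(e',e)$ then force $\alpha=\alpha'$ if both an $e$-item and an $e'$-item are chosen, and impose nothing otherwise. There are $k=\Theta(M)$ knapsack constraints and $n\le Mq^2T=q^{O(1)}$ items. Unless there are no items at all, every weight and capacity is at most $q+1\le T\le n$.

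If the CSP is satisfiable, a satisfying assignment gives $T^M$ solutions.

Suppose instead that every assignment satisfies at most $M/2$ constraints. Fix a knapsack solution. Call $e$ *absent* if no $e$-item is chosen, and let $g$ be the number of absent constraints. Assign to each variable a value that the chosen items give it most often.

Fix a variable $v$ and a value other than the one assigned to it. The constraints whose chosen item gives $v$ this value form at most half of the expander for $v$. Every edge leaving this set ends at an absent constraint. Each absent constraint belongs to two expanders and meets at most $d$ edges in each. Summing over variables and values, at most $2dg/h$ chosen items disagree with our assignment. The assignment therefore violates at most $g+2dg/h$ constraints, so $g\ge\gamma M$.

Thus every solution has at most $(1-\gamma)M$ items. The number of solutions is at most
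$$2^Mq^{2M}T^{(1-\gamma)M}\le T^M\,\frac{(2q^2)^M}{(2q)^{4M}}<T^Mq^{-2M}.$$

For a small enough constant $c$ we have $n^{2ck}\le q^{2M}$. An approximation within a factor $n^{ck}$ then separates the two cases. If it could be computed in time $f(k)\,n^{k/\log^{C_0+1}k}$, we would solve the CSP problem in time $f'(K)\,q^{O(K/\log^{C_0+1}K)}$ for a computable $f'$. This contradicts Theorem 5.1. □
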